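\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{MT}[theorem]{Main Theorem}
\newtheorem{MTS}[theorem]{Motivic Thom-Sebastiani Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\AA{{\mathbf A}}
\def\Gm{{\mathbf G}_{m}}
\def\PP{{\mathbf P}}
\def\ZZ{{\mathbf Z}}
\def\FF{{\mathbf F}}
\def\un{{\mathbf 1}}
\def\SH{{\rm SH}}
\def\pr{{\rm pr}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cP{{\mathcal P}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}
\newcommand{\at}[1]{\langle #1\rangle}
\DeclareMathOperator{\Spec}{Spec}

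\begin{document}

\title[Wild motivic vanishing cycles]{Wild motivic vanishing cycles and the Thom-Sebastiani Theorem in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{}
Let $f : X \to \AA^1$ and $g : Y \to \AA^1$ be functions on varieties over a field $k$, with zero fibers $X_0$ and $Y_0$. Write $f \oplus g$ for the function $(x,y) \mapsto f(x) + g(y)$. A Thom-Sebastiani theorem computes the vanishing cycles of $f \oplus g$ from those of $f$ and $g$. The first one \cite{ST} concerns the monodromy of isolated complex singularities. Denef and Loeser \cite{DL} obtained one for virtual Chow motives. They defined motivic exponential integrals by means of Gauss sums and proved the analogue of
\begin{equation}\label{exp}
\int \exp (\lambda (f \oplus g)) = \int \exp (\lambda f) \cdot \int \exp (\lambda g).
\end{equation}
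Their Thom-Sebastiani formula was refined to Grothendieck rings of varieties in \cite{Lo} and \cite{GLM}. Recently Descombes and Scholbach \cite{DS} lifted it to an isomorphism in the stable motivic homotopy category $\SH$. All these results require $k$ to be of characteristic zero.

\bigskip

In this paper we prove the motivic Thom-Sebastiani isomorphism over every field. We work in $\SH[1/p]$, where $p$ is the exponential characteristic. There is no hypothesis on the singularities, on the coefficient objects or on the ramification.

\subsection{}
The $\ell$-adic theory shows what to expect when $p > 1$. By the work of Deligne, Fu \cite{Fu} and Illusie \cite{Il}, the vanishing cycles of $f \oplus g$ are the local convolution of those of $f$ and $g$. Laumon's local Fourier transformation \cite{La} turns this convolution into a tensor product. Wild inertia cannot be left out: the tame vanishing cycles of $f$ and $g$ may be zero while those of $f \oplus g$ are not (Remark \ref{wild}). So the quasi-unipotent nearby cycles of \cite{A1}, \cite{IS} and \cite{DS} do not suffice.

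Let $D$ denote $\SH[1/p]$, or the categories of modules over a commutative ring spectrum in $\SH(k)[1/p]$, for instance motives with coefficients in $\ZZ[1/p]$. We construct a vanishing cycle functor
$$\Phi_f : D(X) \longrightarrow D(X_0 \times \Gm),$$
in which the factor $\Gm$ carries both the tame and the wild monodromy. As in the $\ell$-adic case, the local convolution $V * V'$ is defined by the vanishing cycles at the origin of the addition map $\AA^2 \to \AA^1$.

\begin{theorem}\label{intro}
Let $k$ be any field, and let $M \in D(X)$ and $N \in D(Y)$.
\begin{enumerate}
\item[(1)] The functor $\Phi_f$ commutes with smooth pull-back and proper push-forward, and it preserves constructible objects.
\item[(2)] There is an isomorphism, natural in $M$ and $N$,
$$\Phi_{f \oplus g}(M \boxtimes N)_{|X_0 \times Y_0 \times \Gm} \simeq \Phi_f(M) * \Phi_g(N).$$
\item[(3)] Assume that $p > 1$ and that $D$ is $\ZZ[1/p,\zeta_p]$-linear. Then $\Phi_f(M)$ and the exponential integral $I_f(M)$ of Definition \ref{defI} determine each other through local Fourier transformations, and
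$$I_{f \oplus g}(M \boxtimes N)_{|X_0 \times Y_0 \times \Gm} \simeq I_f(M) \boxtimes_{\Gm} I_g(N).$$
\end{enumerate}
\end{theorem}

These statements are proved in \ref{defs} and in Theorems \ref{kun}, \ref{MTS} and \ref{four}. Part (3) is the analogue of (\ref{exp}). Corollary \ref{W} gives (2) at a point, or integrated over subvarieties of $X_0$ and $Y_0$ as in \cite{DL}. In characteristic zero, $*$ is the usual convolution by Fermat curves (Proposition \ref{fermat}), and (2) is a form of the additive theorem of \cite{DS}. What is new is the case $p > 1$.

\subsection{}
We start from Ayoub's construction of nearby cycles by path spaces \cite{A1}. We replace the Kummer covers of $\Gm$ by all Katz-Gabber covers \cite{Ka}, and we let the base point vary. This produces a kernel $\cA$ on $\Gm \times \Gm$. The main result (Theorem \ref{MT}) says that a motive may be replaced by its nearby cycles in any computation of cohomology near the special fiber of a fiber product over $\AA^1$. We obtain (2) by making this replacement twice.

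The reduction to special cases is modelled on \cite[Th\'eor\`eme 3.3.46]{A1}, which is also the tool used in \cite{DS}. Temkin's $p$-alterations \cite{Te} take the place of resolution of singularities. For \'etale motives, total nearby cycles, their constructibility and their K\"unneth formula are due to Ayoub \cite{A2}; see also \cite{Pr}. Our categories need not satisfy \'etale descent.

We do not know a version of the theorem in $\SH$ without inverting $p$. We consider only schemes, whereas \cite{DS} allows stacks.

\section{Adding wild monodromy to nearby cycles}

\subsection{}\label{conv}
Schemes are separated and of finite type over $k$, except for generic fibers and perfect closures. Fix a commutative algebra in the $\infty$-category $\SH(k)[1/p]$, and let $D(X)$ be the $\infty$-category of modules over its pull-back to $X$. We use the six operations (\cite{A1}, \cite{CD}) and the following facts.
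\begin{enumerate}
\item[(D1)] $D(X)$ is compactly generated by the objects $h_* \un (n)$, with $h$ projective and $n \in \ZZ$. Compact objects are called constructible. Constructibility is Zariski local and is preserved by $h^*$, $h_!$ and $\otimes$. The functors $h_*$ and $h^!$ commute with colimits \cite[4.2]{CD}.
\item[(D2)] $D$ is continuous \cite[4.3]{CD}. In particular, direct images commute with passage to a generic fiber, and the pull-backs to all points are jointly conservative.
\item[(D3)] Pull-back along a universal homeomorphism is an equivalence \cite{EK}.
\item[(D4)] For products over a field, the K\"unneth morphisms
$$h_* M \boxtimes N \to (h \times 1)_* (M \boxtimes N), \qquad h^! M \boxtimes N \to (h \times 1)^! (M \boxtimes N)$$
are invertible \cite[1.2]{JY}. We use this over $k$ and over $k(u)$.
\end{enumerate}
By (D3), passing to the perfect closure of $k$ changes none of our categories. \emph{We assume from now on that $k$ is perfect.}

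The proofs apply equally to \'etale motives with integral coefficients if $k$ has finite cohomological dimension. In that setting $p$ is automatically invertible.

Pull-backs along projections and open immersions are omitted from the notation. We write $L\at{f}$ for $f^* L$, and $\boxtimes_S$ for the exterior product over $S$. For a finite morphism $e : E \to X$ we put $[E] = e_* \un$. For any scheme $f : X \to \AA^1$ we denote by $i$ and $j$ the inclusions of $X_0 = f^{-1}(0)$ and $X_\eta = f^{-1}(\Gm)$, and we put
$$\chi = \chi_f = i^* j_*.$$
There is a triangle $i^! M \to i^* M \to \chi(M)$. In particular $i^! j_! = \chi[-1]$.

\begin{lem}\label{transfer}
If $E \to X$ is finite \'etale of degree a power of $p$, the unit $\un \to [E]$ has a retraction.
\end{lem}

\begin{proof}
We may assume that $p > 1$ and $D = \SH[1/p]$. It is enough to show that the composite with the trace $[E] \to \un$ is invertible. By (D2) and (D3) we may take $X = \Spec F$, with $F$ a perfect field. The composite is then the class of the trace form in ${\rm GW}(F)[1/p]$, by \cite{Ho}. Its rank is invertible. Elements of rank zero are nilpotent, because $F$ is not formally real. So the class is a unit.
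\end{proof}

\begin{lem}\label{torsion}
Assume that $M \in D(X)$ vanishes over the generic point of $\AA^1$. Then $M = \bigoplus_c M_c$, where $c$ runs over the closed points of $\AA^1$ and $M_c$ is supported on $f^{-1}(c)$. In particular $i^! M \simeq i^* M$ and $\chi(M) = 0$.
\end{lem}

\begin{proof}
For a finite set $\Sigma$ of closed points, let $i_\Sigma$ be the inclusion of $f^{-1}(\Sigma)$ and $j_\Sigma$ that of its complement. By continuity, $\varinjlim j_{\Sigma *} j_\Sigma^* M$ receives no nonzero morphism from a compact object. So it is zero, and $M = \varinjlim i_{\Sigma *} i_\Sigma^! M$.
\end{proof}

\subsection{}
Let $\Gm$ act on $\AA^r \times T$ by homotheties of the first factor, and let $U$ be a stable open subscheme. Denote by $m_n : \Gm \times U \to U$ the map $(\lambda, x) \mapsto \lambda^n x$. We call $Q \in D(U)$ \emph{monodromic} if $m_n^* Q \simeq \pr^* Q$ for some $n \geq 1$ prime to $p$. An object is \emph{quasi-unipotent} if it lies in the localizing subcategory generated by the monodromic ones. Both properties are preserved by tensor products. By base change, they are also preserved by direct and inverse images under equivariant morphisms.

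The next lemma is the well known contraction principle (cf.\ \cite{Sp}).

\begin{lem}\label{contr}
Let $\varpi : \AA^r \times T \to T$ be the projection and $\iota$ the zero section. For quasi-unipotent $Q$ on $\AA^r \times T$, the morphisms $\varpi_* Q \to \iota^* Q$ and $\iota^! Q \to \varpi_! Q$ are invertible. Hence, for quasi-unipotent $Q$ on $\Gm \times T$,
$$q_* Q \simeq \chi(Q) \simeq q_! Q [1],$$
where $q$ is the projection to $T$.
\end{lem}

\begin{proof}
For the first morphism we may assume that $Q$ is monodromic and, by localization, that $\iota^* Q = 0$. Extend $m_n$ to $m : \AA^1 \times \AA^r \times T \to \AA^r \times T$. The object $m^* Q$ vanishes on $\lambda = 0$, so the given isomorphism extends to a morphism $m^* Q \to \pr^* Q$. Consider
$$\varpi_* Q \longrightarrow (\varpi m)_* m^* Q \longrightarrow (\varpi\, \pr)_* \pr^* Q \simeq \varpi_* Q.$$
By homotopy invariance, the last isomorphism is given by restriction to any value of $\lambda$. Taking $\lambda = 1$ shows that the composite is invertible. Taking $\lambda = 0$ shows that it is zero. So $\varpi_* Q = 0$.

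For the second morphism we may assume $\iota^! Q = 0$. Then $m^! Q$ is the direct image of its restriction to $\lambda \neq 0$, which gives a morphism $\pr^! Q \to m^! Q$. The same argument applies with $\varpi_!$ and the arrows reversed. The last assertion follows by taking $j_* Q$ and $j_! Q$.
\end{proof}

\begin{lem}\label{wildlem}
Let $\cT \to \Gm$ be a finite \'etale cover, totally ramified above $0$, whose degree $d$ is a power of $p$. For quasi-unipotent $Q$ on $\Gm \times T$, the morphism $\chi(Q) \to \chi([\cT] \otimes Q)$ is invertible.
\end{lem}

\begin{proof}
We may assume $m_n^* Q \simeq \pr^* Q$. We omit the factor $T$ and denote by $u$ the coordinate of $\AA^1$. The normalization of $\AA^1$ in $\cT$ has a single point above $0$, and this point is rational. Since $k$ is perfect and $n$ is prime to $p$, it has an \'etale neighborhood $S$ on which
$$u = v^n \pi^d.$$
Here $v$ is a unit, and $\pi$ is an \'etale coordinate whose only zero is this rational point.

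For a morphism $h$ compatible with the open and closed parts, let ${\rm Ex}_h(Q) : h^* \chi(Q) \to \chi(h^* Q)$ be the base change morphism. It is compatible with composition. It is invertible if $h$ is smooth or a universal homeomorphism. By proper and \'etale base change, the morphism of the lemma is ${\rm Ex}_u(Q)$ for $u : S \to \AA^1$.

Put $h = (v, \pi^d) : S \to \Gm \times \AA^1$. Then $u = m_n h$ and $\pi^d = \pr\, h$, with $m_n$ and $\pr$ smooth. So the four morphisms
$${\rm Ex}_u(Q), \qquad {\rm Ex}_h(m_n^* Q), \qquad {\rm Ex}_h(\pr^* Q), \qquad {\rm Ex}_{\pi^d}(Q)$$
are all invertible as soon as one of them is. The last one is invertible, since $\pi^d$ is an \'etale map followed by a universal homeomorphism.
\end{proof}

\subsection{The algebra of paths}\label{paths}
A finite \'etale cover of $\Gm = \Spec k[t^{\pm 1}]$ is \emph{special} if it is tame at $\infty$ and its geometric monodromy group has a unique $p$-Sylow subgroup. For $p = 1$ every cover is special. The theorem of Katz and Gabber \cite[1.4.1]{Ka} says that restriction to $\Spec k((t))$ is an equivalence between special covers and finite \'etale $k((t))$-schemes.

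Let $\cC$ be the cofiltered set of special covers attached to the finite Galois subextensions of a separable closure of $k((t))$. For $C$ in $\cC$, let $\Gamma$ be the Galois group, $P$ the wild inertia subgroup and $k_C$ the residue field. The curve $C$ is geometrically connected over $k_C$, and
$$C/P = \Spec k_C[z^{\pm 1}], \qquad z^n = ct,$$
with $c \in k_C^\times$ and $n = n_C$ prime to $p$. The function $z$ is unique up to $k_C^\times$. We put
$$\cP_C = (C \times_{k_C} C)/\Gamma.$$
This is a connected finite \'etale cover of $\Gm \times \Gm$, whose coordinates we call $(u,t)$. The diagonal gives a section $e : \Gm \to \cP_C$ over $u = t$. The function $s = z_1/z_2$ descends to $\cP_C$. It satisfies $s^n = u/t$ and $s \circ e = 1$. The functions $(s,t)$ identify $\cP_{C/P}$ with $\Gm \times \Gm$.

The $\Gamma$-torsors $u^* C$ and $t^* C$ on $\cP_C$ are both equal to $C \times_{k_C} C$. Hence every cover $E$ of $\Gm$ trivialized by $C$ has a \emph{transport isomorphism} $u^* E \simeq t^* E$ over $\cP_C$. It is functorial in $E$, compatible with products, and equal to the identity along $e$. It is the identity everywhere if $E$ comes from $\Spec k$.

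We recall Ayoub's cosimplicial path space $B^\bullet$ \cite[3.4]{A1}. One has $B^r = \Gm^{r+1}$, with coordinates $x_0, \dots, x_r$. The cofaces repeat a coordinate or append $1$, and the codegeneracies omit one of $x_1, \dots, x_r$. We view $B^\bullet$ over $\Gm$ by $x_0$. Let $\cU \in D(\Gm)$ be the colimit over $\Delta^{\rm op}$ of the direct images of $\un_{B^r}$. Each of these is pulled back from $\Spec k$. Over $k$, the cosimplicial scheme $B^\bullet$ is contractible, omission of $x_0$ being an extra codegeneracy. So for $N \in D(T)$ the unit gives
\begin{equation}\label{U}
N \simeq q_* (\cU \boxtimes N).
\end{equation}

The schemes $\cP_C \times_{s, \Gm} B^r$ form a diagram over $\Gm \times \Gm$ indexed by $\cC \times \Delta$. The transition map for $C' \to C$ raises the $x_i$ to the power $n_{C'}/n_C$. Let $\cA$ be the colimit of the direct images of their unit objects. Thus
$$\cA = \varinjlim \cA_C \in D(\Gm \times \Gm),$$
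where $\cA_C$ is the direct image of $\cU\at{s}$ from $\cP_C$. Being a sifted colimit of commutative algebras, $\cA$ is a commutative algebra. The sections $(e,1,\dots,1)$ give a retraction $\varepsilon : \cA\at{t,t} \to \un$ of the unit along the diagonal.

The wild inertia subgroup $P_\infty$ of the absolute Galois group of $k((t))$ has a closed complement \cite[Theorem 2.1]{KPR}. We fix one, $H_\infty$. We call $C$ \emph{split} if $\Gamma = P \rtimes H$, where $H$ is the image of $H_\infty$. Split covers are cofinal, because every open normal subgroup $G'$ contains the open normal subgroup $(G' \cap P_\infty)(G' \cap H_\infty)$. For split $C$ we put $\cT_C = C/H$. This cover has degree $|P|$ and is totally ramified above $0$.

\begin{lem}\label{split}
For split $C$ and $\cT = \cT_C$, there is an isomorphism
$$[\cT]\at{t} \otimes \cA_C \simeq [\cT]\at{t} \otimes [\cT]\at{u} \otimes \cA_{C/P},$$
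compatible with the morphisms from $[\cT]\at{t} \otimes \cA_{C/P}$ to both sides.
\end{lem}

\begin{proof}
The pull-back $t^* \cT$ to $\cP_C$ is $(C \times_{k_C} C)/H$. Moreover $C = \cT \times_{\Gm} C/P$, and $H \simeq \Gamma/P$ acts only on the second factor. So this quotient is the fiber product of $u^* \cT$ and $t^* \cT$ over $\cP_{C/P}$. Now take the direct image of $\cU\at{s}$.
\end{proof}

\begin{prop}\label{key}
Let $g : Y \to \AA^1$ and $N \in D(Y_\eta)$. Let $Q(N)$ be the direct image of $N \otimes \cA\at{u,g}$ from $\Gm \times Y_\eta$ to $\Gm \times Y$. The unit of $\cA$ induces an isomorphism
$$j_* N \simeq \chi_u (Q(N)).$$
In particular, on $Y_\eta$ we have $N \simeq \chi_u (N \otimes \cA\at{u,g})$.
\end{prop}

\begin{proof}
Define $Q_C(N)$ in the same way with $\cA_C$. It suffices to prove the assertion for $Q_C(N)$ with $C$ split.

The object $Q_{C/P}(N)$ is the direct image of $\cU \boxtimes N$ under
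$$\Gm \times Y_\eta \longrightarrow \Gm \times Y, \qquad (s,y) \longmapsto (s^n g(y), y).$$
If $\cU$ is replaced by an object coming from $\Spec k$, this direct image is monodromic. So $Q_{C/P}(N)$ is quasi-unipotent. By Lemma \ref{contr} and (\ref{U}), the unit gives
$$j_* N \simeq q_* Q_{C/P}(N) \simeq \chi_u (Q_{C/P}(N)).$$

It remains to see that $\chi_u$ inverts $Q_{C/P}(N) \to Q_C(N)$. By Lemma \ref{transfer}, $N$ is a direct summand of $N' = [\cT_C]\at{g} \otimes N$, so we may consider $N'$ instead. By Lemma \ref{split}, and since $[\cT_C]$ is dualizable, the morphism becomes
$$Q_{C/P}(N') \longrightarrow [\cT_C]\at{u} \otimes Q_{C/P}(N').$$
We conclude by Lemma \ref{wildlem}.
\end{proof}

\subsection{}\label{defs}
We can now define the functors of the introduction.

\begin{definition}
Let $f : X \to \AA^1$. For $M \in D(X_\eta)$ we set
$$\Psi_f(M) = \chi_f (M \otimes \cA\at{f,t}) \in D(X_0 \times \Gm).$$
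For $M \in D(X)$ we let $\Phi_f(M)$ be the cone of the morphism $i^* M \boxtimes \un \to \Psi_f(M)$ given by the unit of $\cA$.
\end{definition}

By base change and the projection formula, both functors commute with smooth pull-back and proper push-forward. By (D1) they commute with colimits.

Let $\cV$ be the direct image of $\cA$ on $\AA^1 \times \Gm$. Along $u = 0$ we have $i^! \cV = 0$, and the unit $\un \to i^* \cV$ is invertible by Proposition \ref{key}. The localization triangle for $M \otimes \cV\at{f,t}$ therefore gives
\begin{equation}\label{phi}
\Phi_f(M) \simeq i^! (M \otimes \cV\at{f,t})[1].
\end{equation}

\section{Reduction to horizontal covers}

\subsection{}
Let $Z$ be smooth. We call a finite \'etale cover $E \to Z \times \Gm$ \emph{horizontal} if, for some $C$, there is an isomorphism $u^* E \simeq t^* E$ over $Z \times \cP_C$ which is the identity along $e$. The projection formula then gives an $\cA$-linear isomorphism
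\begin{equation}\label{transport}
[E]\at{u} \otimes \cA \simeq [E]\at{t} \otimes \cA,
\end{equation}
which commutes with $\varepsilon$ along $u = t$. With Proposition \ref{key}, it yields
\begin{equation}\label{psiE}
[E] \simeq \Psi_u([E]).
\end{equation}

Fix a scheme $T$. Following \cite{A1}, by a \emph{specialization system} we mean a family of colimit preserving functors
$$\Theta_X : D(X_\eta) \longrightarrow D(X_0 \times T),$$
one for each $X \to \AA^1$, which commute up to isomorphism with Tate twists, smooth pull-back and proper push-forward.

\begin{prop}\label{dev}
Let $\Theta$ be a specialization system. Assume that $\Theta_{Z \times \AA^1}([E])$ is zero (resp.\ constructible) for every horizontal cover $E$. Then $\Theta$ is zero (resp.\ preserves constructible objects).
\end{prop}

\subsection{Proof of Proposition \ref{dev}}
Call an object \emph{good} if it is zero (resp.\ constructible). Call $X$ good if $\Theta_X(\un)$ is good. This property is Zariski local near $X_0$. It ascends along smooth morphisms, and descends along those which have a section. By (D3), it is invariant under finite universal homeomorphisms.

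Let $S$ be a smooth connected curve with a nonconstant map to $\AA^1$ and a single point $o$ above $0$. Let $\pi$ be an \'etale coordinate on $S$ which vanishes exactly at $o$. For a sequence $a = (a_1, \dots, a_r)$ of nonnegative integers, put
$$S_a = \{\pi = w x_1^{a_1} \cdots x_r^{a_r}\} \subset S \times \Gm \times \AA^r.$$
Here $w$ is the coordinate of $\Gm$, and $S_a$ maps to $\AA^1$ through $S$. If all the $a_l$ are zero, the special fiber is empty and $S_a$ is good.

\medskip
\emph{Step 1: $S_a$ is good when $r = 1$.}
Factor $S \to \AA^1$ as a finite purely inseparable map $S \to S'$, of degree $d$, followed by a generically \'etale map. Then $\pi^d$ is an \'etale coordinate on $S'$, and $(w,x) \mapsto (w^d, x^d)$ defines a finite universal homeomorphism $S_a \to S'_a$. Likewise $x \mapsto x^p$ defines a finite universal homeomorphism $S_{pa} \to S_a$. So we may assume that $S \to \AA^1$ is generically \'etale and that $a \geq 1$ is prime to $p$.

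Let $K'$ be the completed local field of $S$ at $o$. The Katz-Gabber theorem extends $\Spec K'$ to a special cover $C'$. It also extends the torsor of $a$-th roots of $\pi$ to a $\mu_a$-torsor $C'' \to C'$, with $C''$ special. Let $Z = \Gm$, with coordinate $w$. Let $E \to Z \times C'$ be the contracted product of $C''$ with the torsor of $a$-th roots of $w^{-1}$. The transport isomorphism of $C''$ is $\mu_a$-equivariant, so $E \to Z \times \Gm$ is horizontal.

Let $\overline C{}'$ be the normalization of $\AA^1$ in $C'$. By hypothesis, the direct image of $\Theta_{Z \times \overline C{}'}([E])$ under the finite map to $Z \times \AA^1$ is good. This map is \'etale on reduced special fibers, where every object is therefore a summand of the pull-back of its direct image. So $\Theta_{Z \times \overline C{}'}([E])$ is good.

The pointed curves $S$ and $\overline C{}'$ have a common \'etale neighborhood over $\AA^1$, with residue field $k(o)$, on which the two torsors agree away from the marked point. Hence $\Theta_{Z \times S}([x^a = \pi/w])$ is good. This is the direct image of $\Theta_{S_a}(\un)$ under the finite map $S_a \to Z \times S$, which is an isomorphism on reduced special fibers. So $S_a$ is good.

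\medskip
\emph{Step 2: every $S_a$ is good.}
We use induction on $r \geq 2$, and then on $\sum a_l$. Let $a^{(l)}$ be the sequence with $a_l$ omitted. The open set $x_l \neq 0$ of $S_a$ is isomorphic to $\Gm \times S_{a^{(l)}}$, so it is good, whatever the exponents. If $a_l = 0$, then $S_a = \AA^1 \times S_{a^{(l)}}$ is good. So assume $a_1 \geq a_2 > 0$.

Put $a' = (a_1 - a_2, a_2, \dots, a_r)$, and let $b : \widetilde S \to S_{a'}$ be the blow-up of $x_1 = x_2 = 0$. Its center lies in the special fiber. Hence $b_* \Theta_{\widetilde S}(\un) = \Theta_{S_{a'}}(\un)$, which is good by induction. The two charts of $\widetilde S$ are $S_a$ and $S_{a''}$, with $a'' = (a_1 - a_2, a_1, a_3, \dots, a_r)$.

Let $\Sigma_1$ and $\Sigma_2$ be the loci $x_1 = \dots = x_r = 0$ in these charts. They are disjoint and closed in $\widetilde S$, and $b$ is a closed immersion on each of them. We have seen that $\Theta_{\widetilde S}(\un)$ is good outside $\Sigma_1 \cup \Sigma_2$. By localization, the direct image under $b$ of its restriction to $\Sigma_1 \cup \Sigma_2$ is good. Taking direct summands, its restriction to each $\Sigma_l$ is good. So $\widetilde S$ is good, and hence so is $S_a$.

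\medskip
\emph{Step 3: log smooth schemes are good.}
Let $X \to S$ be a morphism with $X$ regular, whose reduced fiber above $o$ is a divisor with strict normal crossings. Assume that it is log smooth for the log structures given by this divisor and by $o$. Locally $\pi = w \prod x_l^{a_l}$, where $w$ is a unit and the $x_l$ define the branches. Consider
$$X \times \Gm^r \longrightarrow \Gm \times \AA^r, \qquad w' = w \prod \lambda_l^{-a_l}, \quad x'_l = \lambda_l x_l.$$
The logarithmic cotangent bundle of the target has a basis consisting of the ${\rm dlog}\, x'_l$ and of ${\rm dlog}\, w' + \sum a_l\, {\rm dlog}\, x'_l$. These forms pull back to the ${\rm dlog}\, \lambda_l + {\rm dlog}\, x_l$ and to ${\rm dlog}\, \pi$. By log smoothness ${\rm dlog}\, \pi$ vanishes nowhere, so the pull-backs are everywhere independent. The map is thus log smooth and strict, hence smooth \cite[3.12, 3.8]{Kato}.

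Since $\pi$ is \'etale, the induced $S$-morphism $X \times \Gm^r \to S_a$ is smooth. Therefore $X \times \Gm^r$ is good, and so is $X$.

\medskip
\emph{Step 4: every $X$ is good.}
We use \cite[Theorem 1.2.9]{Te} in the following form. If $X$ is integral and dominates $\AA^1$, there are projective alterations $X' \to X$ and $S \to \AA^1$ of $p$-power degree, with regular sources, and a compatible morphism $X' \to S$. This morphism is log smooth for a finite subset of $S$ and for its inverse image, which is a divisor with strict normal crossings. Outside this finite set the morphism is smooth, so we may add to the set all points above $0$. By Step 3, $X'$ is good.

We now use induction on $\dim X$, and we may assume $X$ reduced. A component which does not dominate $\AA^1$ is good, since its special fiber or the complement of that fiber is empty. Let $b : X' \to X$ be the disjoint union of these components and of alterations as above of the others. Then $X'$ is good.

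There is a dense open set $U \subset X$ such that, over each of its connected components, $b$ is a universal homeomorphism followed by a finite \'etale map of $p$-power degree. Let $M$ and $M'$ be the extensions by zero of $\un_U$ and $\un_{b^{-1}(U)}$. By (D3) and Lemma \ref{transfer}, $M$ is a direct summand of $b_* M'$. The complements of $U$ and of $b^{-1}(U)$ are good by induction. Hence $\Theta_{X'}(M')$ is good, then $\Theta_X(M)$, and finally $\Theta_X(\un)$.

Every projective $X_\eta$-scheme extends to a proper $X$-scheme. So $\Theta_X$ sends the generators in (D1) to good objects, and the proposition follows. \qed

\section{Nearby cycles on a fiber product and the main result}

\subsection{}
Let $f : X \to \AA^1$ and $g : Y \to \AA^1$. The two $\AA^1$-schemes $X \times_{\AA^1} Y$ and $X_0 \times Y$ have the same special fiber $X_0 \times Y_0$.

\begin{MT}\label{MT}
For $M \in D(X_\eta)$ and $N \in D(Y_\eta)$, there is a natural isomorphism
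$$\chi (M \boxtimes_{\Gm} N) \simeq \chi (\Psi_f(M) \boxtimes_{\Gm} N)$$
in $D(X_0 \times Y_0)$. For $M \in D(X)$, it is compatible with the canonical morphisms from $i^* M \boxtimes \chi(N)$ to both sides.
\end{MT}

Ayoub's unipotent and tame nearby cycles have the form $M \mapsto \chi(M \otimes N\at{f})$ with $N \in D(\Gm)$. Taking $Y = \AA^1$, we see that they are recovered from $\Psi_f(M)$.

\begin{proof}
Put $L = (M \boxtimes N) \otimes \cA\at{f,g}$ on $X_\eta \times Y_\eta$, and
$$B(M,N) = (i \times i)^* (j \times j)_* L.$$
We consider three natural morphisms:
\begin{align*}
\alpha &: B(M,N) \longrightarrow \chi (M \boxtimes_{\Gm} N),\\
\beta &: B(M,N) \longrightarrow \chi_g \chi_f (L),\\
\gamma &: \Psi_f(M) \boxtimes_{\Gm} N \longrightarrow \chi_f (L).
\end{align*}
To define $\alpha$, restrict $L$ to the closed subscheme $f = g$ and apply $\varepsilon$. The morphism $\beta$ comes from base change of $(1 \times j)_*$ along $i \times 1$. The morphism $\gamma$ is base change along $g : Y_\eta \to \Gm$, followed by the projection morphism for $N$. We show that all three are invertible. The isomorphism of the theorem is then $\chi_g(\gamma)^{-1} \beta \alpha^{-1}$.

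Fix $Y$ and $N$. As functors of $M$, the sources and targets are specialization systems, with $T = Y_0$ or $T = Y_\eta$. The three morphisms commute with the base change isomorphisms, so their cones are specialization systems too. By Proposition \ref{dev}, we may assume that $X = Z \times \AA^1$ and $M = [E]$, with $E$ horizontal.

Put $N' = [E]\at{g} \otimes N$ on $Z \times Y_\eta$. By (\ref{transport}),
$$L \simeq N' \otimes \cA\at{u,g},$$
compatibly with $\varepsilon$. Proposition \ref{key}, applied to $Z \times Y$, shows that the unit gives isomorphisms
$$\nu : \chi(N') \simeq B(M,N), \qquad \nu' : N' \simeq \chi_u(L).$$
Since $\varepsilon$ is a retraction of the unit, $\alpha \nu$ is the identity. We also have $\beta \nu = \chi_g(\nu')$. Finally (\ref{psiE}) identifies $\gamma$ with $\nu'$. So $\alpha$, $\beta$ and $\gamma$ are invertible.

For $M \in D(X)$, the unit of $\cA$ gives a morphism $M \boxtimes j_* N \to (j \times j)_* L$, and hence $c : i^* M \boxtimes \chi(N) \to B(M,N)$. The composite $\alpha c$ is the canonical morphism. The composite $\beta c$ is
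$$i^* M \boxtimes \chi(N) \longrightarrow \chi (i^* M \boxtimes N) \longrightarrow \chi (\Psi_f(M) \boxtimes_{\Gm} N)$$
followed by $\chi_g(\gamma)$. This proves the last assertion.
\end{proof}

\begin{theorem}\label{kun}
\begin{enumerate}
\item[(1)] The functors $\Psi_f$ and $\Phi_f$ preserve constructible objects.
\item[(2)] The fiber of $\Psi_f(M)$ at $t = 1$ is $\chi_f (M \otimes \cA\at{f,1})$.
\item[(3)] The multiplication of $\cA$ induces an isomorphism
$$\Psi_f(M) \boxtimes_{\Gm} \Psi_g(N) \simeq \Psi (M \boxtimes_{\Gm} N),$$
where the right hand side is formed on $X \times_{\AA^1} Y$.
\end{enumerate}
\end{theorem}

\begin{proof}
Statement (1) follows from Proposition \ref{dev} and (\ref{psiE}). Statement (2) is the invertibility of $\gamma$ when $Y$ is the point $1$.

For (3), Proposition \ref{dev} reduces us to $M = [E]$ with $E$ horizontal. Since (\ref{transport}) is $\cA$-linear, the morphism is identified with the projection morphism
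$$[E]\at{t} \otimes \chi_g (N \otimes \cA\at{g,t}) \longrightarrow \chi_g ([E]\at{t} \otimes N \otimes \cA\at{g,t}).$$
It is invertible because $Z$ is smooth and $[E]$ is dualizable.
\end{proof}

\subsection{}
We shall use the Main Theorem in the following form. We view $j_! \Phi_f(M)$ as an object on the $\AA^1$-scheme $X_0 \times \AA^1$.

\begin{prop}\label{replace}
Let $N \in D(Y)$, and let $h : H \to Y$ be a closed immersion with $h^! N = 0$. For $f : X \to \AA^1$ and $M \in D(X)$, put
$$R(M) = (1 \times h)^! (M \boxtimes_{\AA^1} N) \in D(X \times_{\AA^1} H).$$
Then $R(M)$ vanishes over the generic point of $\AA^1$, and there is a natural isomorphism
$$R(M)_{|X_0 \times H_0} \simeq R(j_! \Phi_f(M))_{|X_0 \times H_0}.$$
\end{prop}

\begin{proof}
Over the generic point, $R(M)$ is $M \boxtimes h^! N = 0$, by (D2) and (D4). So Lemma \ref{torsion} gives
\begin{equation}\label{R}
R(M)_{|X_0 \times H_0} \simeq (1 \times h_0)^! i^! (M \boxtimes_{\AA^1} N),
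\end{equation}
and the same holds for $j_! \Phi_f(M)$.

There is a morphism of localization triangles
$$\begin{array}{ccccc}
i^* M \boxtimes i^! N & \longrightarrow & i^* M \boxtimes i^* N & \longrightarrow & i^* M \boxtimes \chi(N)\\
\downarrow & & \downarrow & & \downarrow\\
i^! (M \boxtimes_{\AA^1} N) & \longrightarrow & i^* (M \boxtimes_{\AA^1} N) & \longrightarrow & \chi (M \boxtimes_{\Gm} N).
\end{array}$$
The middle arrow is invertible. By Theorem \ref{MT} and (D4), the cone of the right arrow is $\chi (\Phi_f(M) \boxtimes_{\Gm} N)$. Since $\chi[-1] = i^! j_!$, we obtain a triangle
$$i^* M \boxtimes i^! N \longrightarrow i^! (M \boxtimes_{\AA^1} N) \longrightarrow i^! (j_! \Phi_f(M) \boxtimes_{\AA^1} N).$$
Apply $(1 \times h_0)^!$. By (D4) the first term becomes $i^* M \boxtimes i^! h^! N = 0$, and the result follows from (\ref{R}).
\end{proof}

\section{Thom-Sebastiani Theorem in arbitrary characteristic}

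\subsection{}
Let $V \in D(T \times \Gm)$ and $V' \in D(T' \times \Gm)$. Then $j_! V \boxtimes j_! V'$ is an object on $T \times T' \times \AA^2$. Denoting the coordinates of $\AA^2$ by $(u,v)$, we define the \emph{local convolution}
$$V * V' = \Phi_{u+v} (j_! V \boxtimes j_! V')_{|u = v = 0} \in D(T \times T' \times \Gm).$$
By Theorem \ref{kun} (1), it preserves constructible objects.

\begin{MTS}\label{MTS}
Let $f : X \to \AA^1$ and $g : Y \to \AA^1$ be morphisms. For $M \in D(X)$ and $N \in D(Y)$, there is a natural isomorphism
$$\Phi_{f \oplus g} (M \boxtimes N)_{|X_0 \times Y_0 \times \Gm} \simeq \Phi_f(M) * \Phi_g(N).$$
\end{MTS}

\begin{proof}
Let $Y_1 = \AA^1 \times Y \times \Gm$, with coordinates $(u,y,t)$, viewed over $\AA^1$ by $u$. Put
\begin{equation}\label{N1}
N_1 = N \otimes \cV\at{u+g,t}, \qquad H = \{u + g = 0\}.
\end{equation}
In the coordinates $(u+g,y,t)$, the object $N_1$ is the exterior product of $N$ and $\cV$. Since $i^! \cV = 0$, (D4) gives $h^! N_1 = 0$. So Proposition \ref{replace} applies to $N_1$. By (\ref{phi}) we have $R(M)[1] = \Phi_{f \oplus g} (M \boxtimes N)$. Hence, after restriction to $X_0 \times Y_0 \times \Gm$,
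$$\Phi_{f \oplus g} (M \boxtimes N) \simeq \Phi_{u \oplus g} (j_! \Phi_f(M) \boxtimes N).$$
The same argument, with the two factors exchanged, replaces $N$ by $j_! \Phi_g(N)$ on the right hand side.
\end{proof}

The product of two functions, treated in characteristic zero in \cite{DS}, is handled in the same way.

\begin{prop}
For $M \in D(X_\eta)$ and $N \in D(Y_\eta)$,
$$\Psi_{fg} (M \boxtimes N)_{|X_0 \times Y_0 \times \Gm} \simeq \Psi_{uv} (\Psi_f(M) \boxtimes \Psi_g(N))_{|u = v = 0}.$$
\end{prop}

\begin{proof}
Let $j_Y$ denote the base changes of $Y_\eta \to Y$. The left hand side is the restriction of $\chi_f\, j_{Y*} ((M \boxtimes N) \otimes \cA\at{fg,t})$. By (D4) over $k(u)$ and Lemma \ref{torsion}, this object is
$$\chi \bigl(M \boxtimes_{\Gm} j_{Y*} (N \otimes \cA\at{ug,t})\bigr).$$
So Theorem \ref{MT} allows us to replace $M$ by $\Psi_f(M)$. We then exchange the factors.
\end{proof}

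\subsection{}
To obtain statements at a point, we show that the convolution of vanishing cycles commutes with base change. Call an object of $D(T \times \Gm)$ \emph{admissible} if it lies in the localizing subcategory generated by the $[\cT_C] \otimes Q$, with $C$ split and $Q$ monodromic. In the next lemma $b$ is a morphism acting on the factor $T$.

\begin{lem}\label{adm}
\begin{enumerate}
\item[(1)] The objects $\Psi_f(M)$ and $\Phi_f(M)$ are admissible.
\item[(2)] Admissible objects are stable under $b^*$, $b_!$, $b^!$ and $\boxtimes_{\Gm}$.
\item[(3)] On admissible objects, $\chi$ commutes with $b^*$, $b_!$ and $b^!$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $C$ be split and $\cT = \cT_C$. By Lemmas \ref{transfer} and \ref{split}, $\chi_f (M \otimes \cA_C\at{f,t})$ is a direct summand of
$$[\cT]\at{t} \otimes \chi_f (M \otimes [\cT]\at{f} \otimes \cA_{C/P}\at{f,t}).$$
The second factor is quasi-unipotent in $t$, because $\cA_{C/P}$ is. Passing to the colimit gives (1).

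The functors $b^*$, $b_!$ and $b^!$ preserve monodromic objects and commute with tensoring by $[\cT]$. For products, note that $[\cT_C]$ is a summand of $[\cT_{C'}]$ when $C'$ dominates $C$. So it suffices to consider $[\cT] \otimes [\cT]$. Let $F$ be the $H$-set $\Gamma/H$, on which we let $\Gamma$ act through $\Gamma \to H$. The $\Gamma$-sets $\Gamma/H \times \Gamma/H$ and $\Gamma/H \times F$ are induced from the same $H$-set. Hence $[\cT] \otimes [\cT] \simeq [\cT] \otimes [E]$, with $E$ trivialized by $C/P$. The transport isomorphism over $\cP_{C/P}$ says that $[E]$ is monodromic. This proves (2).

For (3), Lemma \ref{wildlem} reduces the invertibility of the exchange morphisms to the case of a monodromic object. By Lemma \ref{contr}, $\chi$ is then $q_![1]$, which commutes with $b^*$ and $b_!$. It is also $q_*$, which commutes with $b^!$.
\end{proof}

For a subscheme $W$ of $X_0$, let $\cS_{W,f}(M) \in D(\Gm)$ be the direct image with compact supports of $\Phi_f(M)_{|W \times \Gm}$.

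\begin{cor}\label{W}
For all subschemes $W \subset X_0$ and $W' \subset Y_0$,
$$\cS_{W \times W', f \oplus g} (M \boxtimes N) \simeq \cS_{W,f}(M) * \cS_{W',g}(N).$$
If $M$ and $N$ are constructible, so are all the terms.
\end{cor}

\begin{proof}
By Theorem \ref{MTS}, Lemma \ref{adm} and symmetry, it suffices to show that $V \mapsto V * V'$ commutes with $b^*$ and $b_!$ on admissible objects. Define $N_1$ and $H$ by (\ref{N1}), with $Y = T' \times \AA^1$ and $N = j_! V'$. Then
\begin{align*}
V * V' &\simeq (1 \times h_0)^! \chi (V \boxtimes_{\Gm} N_1)\\
&\simeq (1 \times h_0)^! \chi (V \boxtimes_{\Gm} \Psi_u(N_1))\\
&\simeq \chi (V \boxtimes_{\Gm} h_0^! \Psi_u(N_1)).
\end{align*}
The first isomorphism is (\ref{R}), and the second is Theorem \ref{MT}. The third follows from Lemma \ref{adm} (3), (D4) over $k(u)$ and Lemma \ref{torsion}. The object $h_0^! \Psi_u(N_1)$ is admissible and does not depend on $T$ or $V$. So Lemma \ref{adm} (3) gives the required commutation. The last assertion follows from Theorem \ref{kun} (1).
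\end{proof}

\section{Exponential integrals in positive characteristic}

\subsection{}
In this section $p > 1$, and we assume that $D$ is $\ZZ[1/p,\zeta_p]$-linear. We first recall the Artin-Schreier motive and the global Fourier transformation (compare \cite{CHS} and \cite{Zh}), and we check that \'etale descent is not needed.

If $E \to X$ is an $\FF_p$-torsor, the unit identifies $\un$ with the invariant summand of $[E]$. Indeed this holds after pull-back to $E$, which is conservative by Lemma \ref{transfer}. Fix a nontrivial character of $\FF_p$, and let $\cE \in D(\AA^1)$ be the corresponding summand of $[x^p - x = u]$. Applying the preceding remark to the antidiagonal action on the product of two Artin-Schreier covers, we get
$$\cE\at{u+v} \simeq \cE\at{u} \otimes \cE\at{v}, \qquad \cE\at{0} \simeq \un.$$
In particular $\cE$ is invertible. For $\varpi : \AA^1 \to \Spec k$ we have $\varpi_! \cE = 0$. To see this, note that $\varpi_! \un \to \varpi_! [x^p - x = u]$ is a split monomorphism between two copies of $\un(-1)[-2]$. It is invertible, because ${\rm End}(\un)$ is commutative.

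It follows that the direct image with compact supports of $\cE\at{\lambda u}$ along the variable $\lambda$ is $i_* \un(-1)[-2]$, supported at $u = 0$. Therefore
$$L \longmapsto \pr_! (L\at{\lambda} \otimes \cE\at{\lambda u})$$
is an autoequivalence of $D(\AA^1 \times \Gm)$. Up to twist and shift, its inverse has kernel $\cE\at{-\lambda u}$. It sends $\pr^* Q$ to $i_* Q(-1)[-2]$ for $Q \in D(\Gm)$.

Let $\cW$ be the object whose transform is $\cV$. Since $i^! \cV = 0$, adjunction gives
\begin{equation}\label{Wzero}
\pr_* \cW = 0 \quad \text{in } D(\Gm).
\end{equation}

\subsection{}
The asymptotic behavior of (\ref{exp}) for $\lambda \to \infty$ is expressed by nearby cycles in the variable $y = 1/\lambda$.

\begin{definition}\label{defI}
For $f : X \to \AA^1$ and $M \in D(X)$, put
$$J_f(M) = \Psi_y (M \otimes \cE\at{f/y}) \in D(X \times \Gm).$$
The \emph{exponential integral} $I_f(M)$ is the restriction of $J_f(M)$ to $X_0 \times \Gm$. The \emph{local Fourier transformations} of $D(T \times \Gm)$ are
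$$\cF(V) = I_u (j_! V), \qquad \cF'(V) = \chi_y (V\at{y} \otimes \cW\at{1/y,t}),$$
where $u : T \times \AA^1 \to \AA^1$ is the projection.
\end{definition}

The transformation $\cF$ takes the place of the Gauss sums of \cite{DL}. Statement (1) below is a motivic stationary phase formula in the sense of \cite{La}.

\begin{theorem}\label{four}
There are natural isomorphisms
\begin{enumerate}
\item[(1)] $I_f(M) \simeq \cF(\Phi_f(M))$,
\item[(2)] $\Phi_f(M) \simeq \cF'(I_f(M))$,
\item[(3)] $I_{f \oplus g} (M \boxtimes N)_{|X_0 \times Y_0 \times \Gm} \simeq I_f(M) \boxtimes_{\Gm} I_g(N)$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1), we first show that
\begin{equation}\label{acyclic}
\chi_y (\cE\at{u/y} \otimes \cA\at{y,t}) = 0 \quad \text{on } \AA^1 \times \Gm.
\end{equation}
By (D3) we may substitute $y = z^p$. Put $L = \cA\at{z^p,t}$. The Artin-Schreier cover of $u/z^p$ extends across $z = 0$ to the finite map
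$$\rho : (x,z,t) \longmapsto (u = x^p - z^{p-1} x,\, z,\, t).$$
By smooth base change, $\chi_z(L)$ and $\chi_z(\rho^* L)$ are pull-backs of the same object of $D(\Gm)$. On $z = 0$ the map $\rho$ is a universal homeomorphism. So $\chi_z(L) \to \chi_z(\rho_* \rho^* L)$ is invertible. The summands attached to nontrivial characters therefore vanish, which is (\ref{acyclic}).

Let $N_1$ be the extension by zero of $\cE\at{u/y} \otimes \cA\at{y,t}$ across $H = \{y = 0\}$, viewed over $\AA^1$ by $u$. By (\ref{acyclic}), $h^! N_1 = 0$. Proposition \ref{replace} applies, with $R(M)[1] = J_f(M)$, and gives (1). It also shows that $J_f(M)$ vanishes over the generic point of $\AA^1$.

For (2), let $G$ be the extension by zero of $M \otimes \cE\at{\lambda f} \otimes \cW\at{\lambda,t}$ to $X \times \PP^1 \times \Gm$. Its direct image on $X \times \Gm$ is $M \otimes \cV\at{f,t}$. Let $i$ denote the inclusions of $f = 0$. By (\ref{phi}), $\Phi_f(M)[-1]$ is the direct image of $i^! G$.

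Since $\cE$ is invertible, (D4) identifies the restriction of $i^! G$ to $\lambda \neq \infty$ with $i^! M \boxtimes \cW$. The direct image of the latter is zero, by (D4) and (\ref{Wzero}). By localization, $\Phi_f(M)[-1]$ is therefore the $!$-restriction of $i^! G$ to $\lambda = \infty$. This gives the first isomorphism in
$$\Phi_f(M) \simeq i^! \chi_y (M \otimes \cE\at{f/y} \otimes \cW\at{1/y,t}) \simeq i^! \cF'(J_f(M)),$$
and the second is Theorem \ref{MT} in the variable $y$. By Lemma \ref{torsion}, $J_f(M)$ is the direct sum of $i_* I_f(M)$ and of objects supported on the other closed fibers of $f$. The functor $\cF'$ commutes with sums and with direct images by closed immersions. Hence $i^! \cF'(J_f(M)) \simeq \cF'(I_f(M))$, which proves (2).

For (3), apply Theorem \ref{kun} (3) in the variable $y$, and use $\cE\at{f/y} \otimes \cE\at{g/y} \simeq \cE\at{(f \oplus g)/y}$.
\end{proof}

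\section{Comparison with the classical theories}

\subsection{}
Let $k$ be algebraically closed and let $\ell \neq p$ be a prime. The construction of \ref{paths} makes sense for \'etale sheaves of $\FF_\ell$-vector spaces. The transition maps multiply $H^1(\Gm)$ by $n_{C'}/n_C$, so in this setting $\cA = \varinjlim [\cP_C]$. The fiber of $\cP_C$ at $t = 1$ is $C$. Hence the formula of Theorem \ref{kun} (2) becomes the usual definition of the full nearby cycles.

\begin{remark}\label{wild}
For $p > 1$ there is no Thom-Sebastiani formula involving only tame vanishing cycles, even for \'etale sheaves. Take $f(x) = x^p/(1 - x^{p-1})$ near $x = 0$. This is the Artin-Schreier cover $x^{-p} - x^{-1} = 1/f$. Its vanishing cycles are the reduced regular representation of $\ZZ/p$, which has no invariants under wild inertia. The same holds for $-f$.

On the other hand, the curve $f(x) - f(x') = 0$ has $p$ branches $x' = x/(1 + cx)$, $c \in \FF_p$, at the origin. By Kummer theory, its complement in the strict henselization has $H^1$ of dimension $p$. This dimension would be $1$ if the tame vanishing cycles of $f \oplus (-f)$ were zero.
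\end{remark}

\subsection{}
Assume now that $k$ has characteristic zero. Then $\cP_C$ is the Kummer cover $s^n = u/t$. By Theorem \ref{kun} (2), the fiber of $\Psi_f$ at $1$ is Ayoub's nearby cycle functor. Admissible objects are the quasi-unipotent ones, and their convolution can be computed globally.

\begin{prop}\label{fermat}
Let $V$ and $V'$ be quasi-unipotent, and let $a : \AA^2 \to \AA^1$ be the addition. Put $Q = a_! (j_! V \boxtimes j_! V')$. There is a triangle
$$i^* Q \boxtimes \un \longrightarrow j^* Q \longrightarrow V * V'.$$
\end{prop}

\begin{proof}
The object $\cV$ is now quasi-unipotent in $u$. By (\ref{R}), and by Lemma \ref{contr} applied on $\AA^2$ and on $\AA^1$,
\begin{align*}
V * V' &\simeq \varpi_! ((j_! V \boxtimes j_! V') \otimes \cV\at{u+v,t})[1]\\
&\simeq \varpi_! (Q \otimes \cV)[1] \simeq \Phi_u(Q).
\end{align*}
It remains to see that $\Psi_u(Q') \simeq Q'$ for quasi-unipotent $Q'$. Lemma \ref{contr} gives $\Psi_u(Q') \simeq q_* (Q'\at{u} \otimes \cA)$, and $\varepsilon$ maps this object to $Q'$. We may assume that $Q'$ is monodromic. For $n$ sufficiently divisible, the corresponding term of the colimit is
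$$q_* (Q'\at{s^n t} \otimes \cU\at{s}) \simeq q_* (\cU \boxtimes Q'),$$
and it maps isomorphically to $Q'$ by (\ref{U}).
\end{proof}

For $V = V' = [x^d = u]$, the first two terms of the triangle are the motives with compact supports of the curves $x_1^d + x_2^d = 0$ and $x_1^d + x_2^d = t$ in $\Gm^2$. These are the Fermat curves which define the Jacobi motives of \cite{DL} and the convolution of \cite{Lo}.

\end{document}
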